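\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lin}{\mathrm{lin}}

\begin{document}

\title{Lipschitz or Yudovich: A Dichotomy for All Critical Norms\\ of the Incompressible Euler Equation}
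\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Euler equation is well-posed in a few scaling-critical spaces and ill-posed in many others, and so far each family of spaces has needed its own construction. We treat all critical spaces at once, in every dimension $d\ge2$. Let $X$ be any norm with the Fatou property that is invariant under isometries and the Euler scaling. If small smooth data stay bounded in $X$ for a short time, then either $X$ controls the Lipschitz norm of the velocity together with an infinite family of singular integrals of its gradient, or $d=2$ and $X$ is equivalent to the supremum of the vorticity. Thus Yudovich's theorem is the only critical well-posedness theorem beyond the Lipschitz class. For every other critical norm, a generic datum has no admissible solution that stays in $X$.
\end{abstract}

\section{Introduction}

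The incompressible Euler equation on $\R^d$, $d\ge2$, is
\begin{equation}\label{Euler}
\dt u+u\cdot\nabla u+\nabla p=0,\qquad \nabla\cdot u=0 .
\end{equation}
It is invariant under the scaling $u\mapsto\lambda^{-1}u(t,\lambda x)$, which does not change time. A norm that is invariant under this scaling is called \emph{critical}. Two kinds of critical norms are known to be propagated by \eqref{Euler}. The first kind, such as the Besov norm $\dot B^{1}_{\infty,1}$, controls $\|\nabla u\|_{L^\infty}$. The second consists of one example, the supremum of the vorticity in two dimensions \cite{Y1}. It is natural to look for a third kind. A leading candidate was $BMO$ vorticity, for which Vishik proved uniqueness \cite{V2}, but Shikh Khalil \cite{SK} recently obtained norm inflation there. The goal of this work is to prove that there is no third kind. The precise statement is in Subsection \ref{SubMain}.

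\subsection{Overview of well-posedness and ill-posedness results}

For the classical theory in H\"older and Sobolev spaces we refer to \cite{MB}. At critical regularity, well-posedness in $B^{d/p+1}_{p,1}$ is due to Vishik \cite{V1}, Chae \cite{C}, and Pak and Park \cite{PP}. All of these spaces embed in the Lipschitz class. In two dimensions, Yudovich's theorem \cite{Y1} extends to some classes of slightly unbounded vorticity \cite{Y2,V2,BK}, whose defining norms are not scale invariant. Further away from $L^\infty$, non-uniqueness without forcing has recently been obtained by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ}.

Strong ill-posedness at critical regularity was first proved by Bourgain and Li \cite{BL1}, in $W^{d/p+1,p}$ and in $B^{d/p+1}_{p,q}$ for $1<p<\infty$, $q>1$ and $d=2,3$. Simpler proofs in the Sobolev case were found by Elgindi and Jeong \cite{EJ} and by Kim and Jeong \cite{KJ}. The space $C^1$ was treated by Elgindi and Masmoudi \cite{EM} and by Bourgain and Li \cite{BL2}. Lorentz spaces are considered in \cite{KJ} and by Bang and Cheskidov \cite{BC}. Shikh Khalil treated $BMO$ vorticity in \cite{SK}, where one also finds an account of the case $B^1_{\infty,q}$, $1<q<\infty$, and a fuller survey. Each of these works starts from explicit data adapted to the space and estimates that particular norm along the flow. Together they suggest a general principle, which to our knowledge has not been proved.

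\subsection{Main result}\label{SubMain}

All vector fields in this paper are divergence free. We write $\omega$ for the vorticity of $u$.

\begin{definition}\label{DefCrit}
A \emph{critical norm} is a function $u\mapsto\|u\|_X\in[0,\infty]$, defined on tempered vector fields, with the following properties.
\begin{itemize}
\item[(X1)] It is a seminorm, and it is finite on Schwartz fields.
\item[(X2)] It is invariant under $u\mapsto\lambda^{-1}O^Tu(\lambda Ox+x_0)$ for $\lambda>0$, $O\in O(d)$, $x_0\in\R^d$.
\item[(X3)] If $\nabla u_n\to\nabla u$ in $\mathcal S'$, then $\|u\|_X\le\liminf\|u_n\|_X$.
\item[(X4)] $\|\nabla u\|_{\dot B^0_{\infty,\infty}}\le C\|u\|_X$.
\end{itemize}
\end{definition}

Condition (X4) only excludes degenerate cases. By (X2), it follows as soon as $X$ bounds one Littlewood--Paley block of $\nabla u$ at one point. We do not assume that $X$ behaves well under products, cutoffs, singular integrals or changes of variables.

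We use a very weak notion of well-posedness, which asks for neither continuity of the solution map nor a linear bound.

\begin{definition}\label{DefProp}
A critical norm is \emph{propagated} if there are $\epsilon,T,K>0$ with the following property. If $u$ is a smooth solution of \eqref{Euler} on $[0,t]$, where $t\le T$, and if $u_0\in C_c^\infty(B_1)$ and $\|u_0\|_X+\|u_0\|_{L^2}<\epsilon$, then $\|u(t)\|_X\le K$.
\end{definition}

Failure of this property is what is usually called norm inflation, or strong ill-posedness.

\begin{thmA}[Dichotomy for critical norms]
Let $d\ge2$, and let $X$ be a critical norm that is propagated. Then one of the following holds, with constants independent of $u\in L^2$.
\begin{itemize}
\item[(a)] $\|\nabla u\|_{L^\infty}\le C\|u\|_X$, and $\|R_1^{2k}\partial_1u_1\|_{L^\infty}\le C_k\|u\|_X$ for every $k\ge1$, where $R_1$ is the first Riesz transform.
\item[(b)] $d=2$ and $C^{-1}\|\omega\|_{L^\infty}\le\|u\|_X\le C\|\omega\|_{L^\infty}$.
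\end{itemize}
\end{thmA}

In all other cases local existence itself fails. Let $X_0$ be the closure of the $C_c^\infty$ fields for the norm $\|u\|_X+\|u\|_{L^2}$. It is a Banach space by (X3). A weak solution $u\in C_w([0,T];L^2)$ is \emph{admissible} if $\|u(t)\|_{L^2}\le\|u_0\|_{L^2}$ for all $t$.

\begin{thmB}[Generic non-existence]
Let $X$ be a critical norm that satisfies neither (a) nor (b). Then for every $u_0$ in a dense $G_\delta$ subset of $X_0$, and every $T>0$, there is no admissible weak solution on $[0,T]$ with datum $u_0$ and $\operatorname{ess\,sup}_{t\le T}\|u(t)\|_X<\infty$.
\end{thmB}

\begin{corollary}\label{Cor}
In every dimension $d\ge2$, norm inflation and generic non-existence hold for
\begin{itemize}
\item[(i)] every critical norm with $\|u\|_X\le C\|\nabla u\|_{\dot B^d_{1,q}}$ for some $q>1$;
\item[(ii)] the sum of such a norm and $\|\omega\|_{L^\infty}$, unless $d=2$ and the sum is equivalent to $\|\omega\|_{L^\infty}$;
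\item[(iii)] the Lipschitz norm $\|\nabla u\|_{L^\infty}$.
\end{itemize}
\end{corollary}

By standard embeddings, (i) covers $\nabla u$ in $BMO$, in $\dot B^{d/p}_{p,q}$ for $1\le p\le\infty$ and $q>1$, in $\dot F^{d/p}_{p,q}$ for $1<p\le\infty$, and in the critical Sobolev--Lorentz spaces with $1<p<\infty$ and second index $q>1$.

\begin{remark}
Both alternatives occur: (a) for the Besov norms with $q=1$, and (b) by Yudovich's theorem. If a norm satisfies (X2) only up to a constant, we replace it by its supremum over the group.
\end{remark}

\begin{remark}\label{RemZyg}
If $d\ge3$ and $X$ does not control the symmetric part of $\nabla u$, the proof gives more. The inflation and the non-existence then take place in the weakest critical norm, $\|\nabla u(t)\|_{\dot B^0_{\infty,\infty}}$.
\end{remark}

\begin{remark}
We do not claim that (a) is sufficient for propagation. Unlike the constructions for specific spaces in \cite{BL1,SK}, our argument gives no rate of inflation, and the data in Theorem B need not have compact support.
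\end{remark}

\subsection{Sketch of the proof}

Since nothing is known about $X$ beyond its symmetries, we can neither write down bad data nor estimate the norm of a solution. Three ideas replace these two steps.

\medskip
\textbullet\ \textit{The failure of an embedding produces the data.} Suppose that $X$ does not control some component of $\nabla u$. Averaging a counterexample over rotations and over a long range of dilations turns it into an explicit field, spread over many scales, with arbitrarily small $X$ norm. We call its angular part a \emph{null profile}. These fields play the role of the slowly varying data in \cite{BL1,SK}.

\medskip
\textbullet\ \textit{Null profiles steer the velocity gradient at a point for free.} Each scale of such a field sees the larger scales as a linear flow. This leads to an ordinary differential equation on the space of paths $t\mapsto\nabla u(t,0)$, in which the independent variable is the amount of vorticity added at small scales. Its solutions are realized by Euler flows at no cost in $X$. We show that they reach arbitrarily large strain. Reductions of this type go back to Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{E}. We justify ours with Cauchy's invariants in the Wiener algebra, a device used for other purposes by Zheligovsky and Frisch \cite{ZF}.

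\medskip
\textbullet\ \textit{A propagated norm acquires new symmetries.} As in Bourgain and Li \cite{BL1}, we place a small-scale test field in a large deformation. Instead of computing its norm, we conclude that a propagated norm which does not control the strain is invariant, up to a constant, under anisotropic stretching. For $d\ge3$, vortex stretching makes this impossible. For $d=2$, we use the new invariance to flatten a test field, bend it with a very weak flow, and unflatten it. So the norm is also invariant under all nonlinear shears, and this forces it to be the supremum of the vorticity.

\subsection{Notation}

We write $(\nabla u)_{ij}=\partial_ju_i$ and $\omega=\nabla u-\nabla u^T$. For $d=2$ we identify $\omega$ with the scalar $\partial_1u_2-\partial_2u_1$. The \emph{strain} is $\sym\nabla u$. A \emph{smooth} solution is one that is continuous in time with values in every $H^n$. We say that $X$ \emph{controls} an operator $\cT$ if $\|\cT u\|_{L^\infty}\le C\|u\|_X$ for all $u\in L^2$.

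The Littlewood--Paley blocks are $\Delta_j$, the orthogonal projection onto $\xi^\perp$ is $P_\xi$, and $d\theta$ is the normalized measure on $S^{d-1}$. We set
\[
J=e_2\otimes e_1-e_1\otimes e_2,\qquad A_0=\operatorname{diag}\Big(1,-\frac1{d-1},\dots,-\frac1{d-1}\Big),\qquad H=O(1)\times O(d-1).
\]
A trace-free matrix that commutes with $H$ is a multiple of $A_0$. A \emph{path} is a continuous map $A$ from an interval $[0,\tau]$ to the trace-free matrices. Its deformation $L(t)$ is defined by $\dot L=AL$, $L(0)=I$.

\subsection{Organization}

Section \ref{SecPre} collects preliminary facts, and Section \ref{SecProf} constructs null profiles. We introduce the leading order model in Section \ref{SecModel} and analyze it in Section \ref{SecEst}. Section \ref{SecRem} shows that the Euler equation realizes the model. Section \ref{SecSym} derives the additional symmetries of a propagated norm. The main results are proved in Section \ref{SecMain}.

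\section{Preliminary Results}\label{SecPre}

Throughout, $X$ is a critical norm.

\begin{lemma}\label{LemAv}
(i) Let $\mu$ be a finite signed measure on the group in (X2), with dilation factors in a compact subset of $(0,\infty)$. Then $\|\int g\cdot u\,d\mu(g)\|_X\le|\mu|\,\|u\|_X$ for $u\in L^2$, where $|\mu|$ is the total variation.

(ii) If $\nabla u\in L^2$, then $\|u\|_X\le C\|\nabla u\|_{\dot B^d_{1,1}}$. In particular, $\|\cdot\|_X$ is continuous on Schwartz fields.
\end{lemma}

\begin{proof}
The integral in (i) is an $L^2$ limit of Riemann sums, so (X1)--(X3) apply. For (ii), write $\Delta_0u=\sum_i(\Delta_0u_i)*\kappa_i$, where $\hat\kappa_i=\tilde\varphi(\xi)P_\xi e_i$ and $\tilde\varphi$ is a cutoff to a slightly larger annulus. Each $\kappa_i$ is a Schwartz field, so (i) gives $\|\Delta_0u\|_X\le C\|\Delta_0u\|_{L^1}$. Now rescale, sum over $j$, and use (X3).
\end{proof}

Let $\cD$ be the class of fields $u\in\bigcap_nH^n$ with $\nabla u\in\dot B^d_{1,1}$. It contains the Schwartz fields. For $d=2$ it also contains the fields whose vorticity is in $C_c^\infty$ and has mean zero.

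\begin{lemma}\label{LemExt}
If $X$ is propagated, the bound in Definition \ref{DefProp} holds for all $u_0\in\cD$ with $\|u_0\|_X<\epsilon$.
\end{lemma}

\begin{proof}
For $u_0\in C_c^\infty$, the scaling with $\lambda$ large shrinks the support and the $L^2$ norm, and changes neither time nor $\|\cdot\|_X$. A general $u_0\in\cD$ is a limit of $C_c^\infty$ fields in $H^n\cap\dot B^{d+1}_{1,1}$. To see this, truncate in frequency, write the result as the divergence of an antisymmetric matrix field, which lies in every $W^{k,1}$, and cut off this matrix field in space. We conclude by Lemma \ref{LemAv}(ii), continuous dependence in $H^n$, and (X3).
\end{proof}

Perturbations $w$ of a background flow $U$ satisfy
\begin{equation}\label{Pert}
\dt w+(U+w)\cdot\nabla w+(\nabla U)w+\nabla\tilde p=0 .
\end{equation}
For integers $n>d/2+1$, the usual energy estimate reads
\begin{equation}\label{Energy}
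\frac d{dt}\|w\|_{H^n}\le C_n\big(\|\nabla U\|_{C^n}+\|\nabla w\|_{L^\infty}\big)\|w\|_{H^n}.
\end{equation}
If $U=A(t)x$ for a path $A$, then $W(t,y)=L^{-1}w(t,Ly)$ is divergence free and solves
\[
\dt W+W\cdot\nabla W+2L^{-1}ALW+(L^TL)^{-1}\nabla\tilde p=0 .
\]
The coefficients depend only on time. Hence smooth solutions exist locally, continue as long as $\nabla w$ is bounded, and satisfy $W\in C^1_tH^n$.

The next lemma says that a field placed at a very small scale sees only the linear part of the ambient flow. If $u$ is a smooth solution of \eqref{Euler} that is odd in $x$, we call $A(t)=\nabla u(t,0)$ the \emph{path of $u$}. Put $U_\lambda(t,x)=\lambda u(t,x/\lambda)$. Then $w$ solves \eqref{Pert} with $U=U_\lambda$ exactly when $u+\lambda^{-1}w(t,\lambda x)$ solves \eqref{Euler}.

\begin{lemma}\label{LemZoom}
Let $w$ be a smooth solution of \eqref{Pert} on $[0,\tau]$ with $U=A(t)x$. Assume that either $U_j=A_j(t)x$ with $A_j\to A$ uniformly, or $U_j=U_{\lambda_j}$ with $\lambda_j\to\infty$ for an odd smooth solution $u$ with path $A$. Then, for large $j$, the solution $w_j$ of \eqref{Pert} with background $U_j$ and datum $w(0)$ exists on $[0,\tau]$, and $w_j\to w$ in $C([0,\tau];H^n)$ for every $n$.
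\end{lemma}

\begin{proof}
In both cases $\nabla U_j$ is bounded in every $C^n$, and $U_j\to Ax$ locally with all spatial derivatives, uniformly in time. Given $\eta>0$, approximate $W$ within $\eta$ in $C^1_tH^{n+1}$ by a divergence-free field with compact support in $y$. The corresponding field $\tilde w$ solves \eqref{Pert} for $U=Ax$ with an error $O(\eta)$ in $C_tH^n$. Since it has compact support, it solves \eqref{Pert} for $U=U_j$ with an error $O(\eta)+o(1)$. The $H^n$ energy estimate for $w_j-\tilde w$ has constants independent of $j$ and $\eta$. It gives existence on $[0,\tau]$ and $\limsup_j\|w_j-w\|_{C_tH^n}\le C\eta$.
\end{proof}

\section{Critical Norms and Multi-scale Profiles}\label{SecProf}

A \emph{profile} is a smooth odd tangent vector field $b$ on $S^{d-1}$. For $a\in C_c^\infty(\R)$ we define the odd Schwartz field
\begin{equation}\label{Block}
w_{b,a}(x)=\int_\R\int_{S^{d-1}}a(r)\,e^{-r}\,b(\theta)\sin(e^r\theta\cdot x)\,d\theta\,dr .
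\end{equation}
Rescaling $w_{b,a}$ amounts to translating $a$. We call $a$ a \emph{density} if $a\ge0$ and $\int a=1$.

\begin{definition}
A profile $b$ is \emph{null} if $\inf\|w_{b,a}\|_X=0$, where the infimum is over all densities.
\end{definition}

To a profile $m$ we associate the operator $\widehat{\cT_mu}(\xi)=i|\xi|\,m(\xi/|\xi|)\cdot\hat u(\xi)$. Then
\begin{equation}\label{Tm}
\cT_mw_{b,a}(0)=\langle m,b\rangle_{L^2(S^{d-1})}\int a .
\end{equation}
We will use the following \emph{elementary} profiles. The first is $J\theta$, for which $\cT_{J\theta}u=\partial_1u_2-\partial_2u_1$. The others are the spherical gradients of the zonal harmonics of degree $2n$,
\[
m_n(\theta)=\gamma_n(\theta_1)P_\theta e_1,\qquad n\ge1 ,
\]
where $\gamma_n$ is an odd polynomial of degree $2n-1$. We normalize $\gamma_1(\theta_1)=\theta_1$, so that $\cT_{m_1}u=\partial_1u_1$. The operator $u\mapsto R_1^{2k}\partial_1u_1$ is a linear combination of $\cT_{m_1},\dots,\cT_{m_{k+1}}$. By rotation invariance, $X$ controls the strain if and only if it controls $\cT_{m_1}$, and it controls the vorticity if and only if it controls $\cT_{J\theta}$.

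\begin{proposition}\label{PropNull}
Let $m$ be an elementary profile. Then $m$ is null if and only if $X$ does not control $\cT_m$.
\end{proposition}

\begin{proof}
If $m$ is null, \eqref{Tm} shows that $\cT_m$ is not controlled. Conversely, suppose that $\cT_m$ is not controlled, and let $\eta>0$. Truncation in frequency is convolution with a kernel bounded in $L^1$. So Lemma \ref{LemAv}(i) and a translation give $u\in L^2$, with $\hat u$ compactly supported away from the origin, such that
\[
\cT_mu(0)=\|m\|_{L^2}^2,\qquad \|u\|_X<\eta .
\]

We first average over $O(d)$. The rotations of $m$ span an absolutely irreducible representation $V$, which consists either of the Killing fields or of the gradients of the spherical harmonics of degree $2n$. By the standard decomposition into vector spherical harmonics, $V$ occurs exactly once among the tangent fields on the sphere. Schur orthogonality then shows that, with $\chi(O)=\dim V\,\langle m,O\cdot m\rangle/\|m\|^2$, the operator
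\[
b\mapsto\int_{O(d)}\chi(O)\,O\cdot b\,dO
\]
is the orthogonal projection onto the line spanned by $m$. Apply the same average to $u$. It acts on $\hat u$ by this projection on each sphere $|\xi|=e^r$, so it does not change $\cT_mu(0)$. Since $u$ is real and $m$ is odd, the result has the form \eqref{Block} with $b=m$ and a real, compactly supported $a\in L^2$. By \eqref{Tm}, $\int a=1$. One more average, over dilations, makes $a$ smooth. By Lemma \ref{LemAv}(i), $\|w_{m,a}\|_X\le C\eta$, where $C$ depends only on $m$.

It remains to replace $a$ by a density. Fix a density $\phi$, let $\phi_R=R^{-1}\phi(\cdot/R)$, and write $a-\phi=g'$ with $g\in C_c^\infty$. Then $\phi*\phi_R=a*\phi_R-g*\phi_R'$ is a density. Convolution in $r$ is an average over dilations, so
\[
\|w_{m,\phi*\phi_R}\|_X\le\|w_{m,a}\|_X+\|\phi_R'\|_{L^1}\|w_{m,g}\|_X\le C\eta+O(R^{-1}).
\]
Let $R\to\infty$ and then $\eta\to0$.
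\end{proof}

\section{Leading Order Model}\label{SecModel}

The linearization of \eqref{Pert} with $U=A(t)x$ has the Kelvin wave solutions $v(t)\sin(k(t)\cdot x)$ (see \cite{CC}), where
\begin{equation}\label{Kelvin}
\dot k=-A^Tk,\qquad \dot v=-Av+2\,\frac{k\cdot Av}{|k|^2}\,k,\qquad k\cdot v=0 .
\end{equation}
For a profile $b$, let $k(t,\theta)$ and $v(t,\theta)$ be the solutions with $k(0)=\theta$ and $v(0)=b(\theta)$, and set
\[
\cQ_b[A](t)=\int_{S^{d-1}}v(t,\theta)\otimes k(t,\theta)\,d\theta .
\]
By superposition, the solution $w_\lin$ of the linearized equation with datum $w_{b,a}$ satisfies
\begin{equation}\label{LinGrad}
\nabla w_\lin(t,0)=\cQ_b[A](t)\qquad\text{for every density }a .
\end{equation}
The map $\cQ_b$ sends paths on $[0,\tau]$ to paths, and it is Lipschitz on bounded sets for the uniform norm. Our leading order model is the following ordinary differential equation in the space of paths:
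\begin{equation}\label{Model}
\partial_sA^s=\cQ_b[A^s].
\end{equation}
If $A^s(t)$ is a solution and $\mu>0$, then so is $\mu A^{s/\mu}(\mu t)$.

We need \eqref{Model} explicitly in two cases.

\medskip
\noindent\textbf{Axisymmetric paths.} Let $A=\dot\ell(t)A_0$ with $\ell(0)=0$, so that $L=e^{\ell A_0}$. Let $b=\gamma(\theta_1)P_\theta e_1$ with $\gamma$ odd. Because $A$ is symmetric, \eqref{Kelvin} gives $k=L^{-T}\theta$ and $v=P_kL^{-T}b=\gamma(\theta_1)e^{-\ell}P_ke_1$. The matrix $\cQ_b[A](t)$ commutes with $H$. Computing its $(1,1)$ entry, we find $\cQ_b[A]=q(\ell)A_0$, where
\begin{equation}\label{q}
q(\ell)=e^{-2\ell}\int_{S^{d-1}}\frac{\gamma(\theta_1)\,\theta_1(1-\theta_1^2)}{1-(1-z)\theta_1^2}\,d\theta,\qquad z=e^{-2d\ell/(d-1)} .
\end{equation}
So the model preserves this class of paths, and it becomes
\begin{equation}\label{ModelAxi}
\partial_s\dt\ell=q(\ell),\qquad \ell(s,0)=0 .
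\end{equation}

\noindent\textbf{The profile $J\theta$ in two dimensions.} Identify $\R^2$ with $\mathbb C$, and write $Ax=i\varpi x+\sigma\bar x$ and $Lx=\alpha x+\beta\bar x$. The size of $\sym A$ is $|\sigma|$. The quantity $\nu=\beta/\bar\alpha$ satisfies $|\nu|<1$ and $\dot\nu=2i\varpi\nu+\sigma-\bar\sigma\nu^2$. The vorticity of a Kelvin wave is transported, so $v=Jk/|k|^2$, and $k=\alpha\theta-\beta\bar\theta$. Hence
\[
(v\otimes k)x=\frac i2\Big(x+\frac k{\bar k}\bar x\Big),\qquad \frac k{\bar k}=\frac{\alpha\theta^2-\beta}{\bar\alpha-\bar\beta\theta^2}.
\]
The last expression is holomorphic in $\theta^2$ on the closed unit disc, so its mean is $-\nu$. If the initial path $A^0$ is symmetric, the model therefore gives $\varpi=s/2$ and
\begin{equation}\label{ModelRot}
\partial_s\sigma=-\frac i2\nu,\qquad \dt\nu=is\nu+\sigma-\bar\sigma\nu^2,\qquad \nu(s,0)=0 .
\end{equation}
Since $|\nu|<1$, the solution exists for all $s$.

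\section{Leading Order Model Main Estimates}\label{SecEst}

We now show that each elementary profile drives the model to large strain. For the profiles $m_n$, a fixed deformation is reached in an arbitrarily short time.

\begin{proposition}\label{PropAxi}
For each $n\ge1$ there are $\ell_*>0$ and a choice of $b=\pm m_n$ with the following property. Let $\tau>0$, and let $\ell^0\in C^1[0,\tau]$ satisfy $\ell^0(0)=0$, $\dot\ell^0>0$ and $\ell^0(\tau)<\ell_*$. Then the solution of \eqref{Model} with $A^0=\dot\ell^0A_0$ reaches, at a finite $s$, a path $\dot\ell A_0$ with
\[
\dot\ell>0\ \text{ on }[0,\tau],\qquad \ell(\tau)=\ell_* .
\]
If $n=1$, then $\ell_*>0$ can be chosen arbitrarily.
\end{proposition}

\begin{proof}
The integral in \eqref{q} is analytic in $1-z$, with Taylor coefficients
\[
\int\gamma_n(\theta_1)\theta_1^{2j+1}(1-\theta_1^2)\,d\theta,\qquad j\ge0 .
\]
They do not all vanish, because $\gamma_n$ is a nonzero odd polynomial. So after choosing the sign of $b$, we have $q>0$ on some interval $(0,\ell_*]$. For $b=m_1$ the integrand in \eqref{q} is nonnegative, and $q>0$ everywhere.

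As long as $\dt\ell(s,\cdot)>0$ and $\ell(s,\tau)\le\ell_*$, the function $\ell(s,\cdot)$ takes values in $[0,\ell_*]$. By \eqref{ModelAxi}, $\partial_s\dt\ell$ is then bounded and nonnegative. So the solution continues, $\dt\ell\ge\dot\ell^0>0$, and
\[
\partial_s\ell(s,\tau)\ge\frac\tau2\min\{q(l):\ \ell^0(\tau/2)\le l\le\ell_*\}>0 .
\]
Hence $\ell(s,\tau)$ reaches $\ell_*$ at a finite $s$.
\end{proof}

The profile $J\theta$ initially produces only rotation. For $d\ge3$ the rotation creates strain, and for $d=2$ it amplifies any strain that is present.

\begin{proposition}\label{PropRot}
Let $b=J\theta$. Let $A^0$ be a path on $[0,\tau_0]$, equal to $0$ if $d\ge3$, and equal to $\dot\ell^0A_0$ with $\dot\ell^0(0)\neq0$ if $d=2$. For every $\Lambda$ there are $\tau\le\tau_0$ and $s>0$ such that the solution of \eqref{Model} on $[0,\tau]$ exists up to $s$ and satisfies $\sup_{t\le\tau}|\sym A^s(t)|>\Lambda$.
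\end{proposition}

\begin{proof}
Let $d\ge3$, and solve \eqref{Model} on $[0,\tau_0]$ for small $s$. Since $\cQ_b[A](0)=J/d$ for every path $A$, we have $A^s(0)=sJ/d$. By \eqref{Kelvin}, at $t=0$ we have $v_d=0$ and $\dot v_d=-\frac{2s}d(\theta_1^2+\theta_2^2)\theta_d$. Therefore
\[
\frac d{dt}\big(\cQ_b[A^s]\big)_{dd}\Big|_{t=0}=-\frac{2s}d\int(\theta_1^2+\theta_2^2)\theta_d^2\,d\theta\neq0\qquad(s>0).
\]
So $\sym A^s$ does not vanish identically. The rescaled solution $\mu A^{s/\mu}(\mu t)$ also starts from the zero path, and it gives the claim for large $\mu$.

Let $d=2$. In \eqref{ModelRot}, replace $(s,t,\nu)$ by $(\mu s,t/\mu,\nu/\mu)$. The quadratic term acquires a factor $\mu^{-2}$, and the initial path becomes $\dot\ell^0(t/\mu)$. As $\mu\to\infty$, the solution converges on compact sets to $\dot\ell^0(0)$ times the solution of
\[
\partial_s\sigma=-\frac i2\nu,\qquad \dt\nu=is\nu+\sigma,\qquad \sigma(0,t)=1,\quad \nu(s,0)=0 .
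\]
It suffices to show that $\sigma(1,\cdot)$ is unbounded for this linear system. By iteration, $\sigma$ grows at most exponentially in $t$ for $s\le1$. For large real $p$, its Laplace transform in $t$ satisfies $\partial_s\hat\sigma=-\frac i2(p-is)^{-1}\hat\sigma$, and so
\[
\hat\sigma(1,p)=\frac1p\Big(\frac{p-i}p\Big)^{1/2}.
\]
If $\sigma(1,\cdot)$ were bounded, this identity would extend analytically to $\operatorname{Re}p>0$, with a left side that is $O(1/p)$ as $p\downarrow0$. But the right side has size $p^{-3/2}$.
\end{proof}

\section{Remainder Estimate}\label{SecRem}

In this section we show that the model with a null profile is realized by Euler flows. A density $a$ for which $\|w_{b,a}\|_X$ is small may be spread over a huge number of scales, so the following estimate must be uniform in $a$.

\begin{lemma}\label{LemRem}
Let $A$ be the path of an odd smooth solution on $[0,\tau]$, and let $b$ be a profile. There are $h_0,C>0$, depending only on $b$, $\tau$ and an upper bound for $\sup|A|$, such that the following holds for all $0<h\le h_0$ and all densities $a$. The solution of \eqref{Pert} with $U=Ax$ and datum $hw_{b,a}$ exists on $[0,\tau]$, and
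\[
\big|\nabla w(t,0)-h\,\cQ_b[A](t)\big|\le Ch^2 .
\]
\end{lemma}

\begin{proof}
Let $\cW$ be the Wiener algebra of functions with integrable Fourier transform. It is a Banach algebra contained in $L^\infty$, and \eqref{Block} gives $\|\nabla w_{b,a}\|_\cW\le C$ for every density.

Differentiating \eqref{Euler} at the origin shows that $\dot A+A^2$ is symmetric. Hence $Ax$ and $Ax+w$ are solutions of the Euler equation, with quadratically growing pressure. Write the flow of $Ax+w$ as $\Phi(t,y)=L(t)(y+\zeta(t,y))$, and let $G=\nabla\zeta$. Since $y+\zeta$ is the flow of $W$, we have $G\in C^1_t\cW$ on the interval of existence.

By Cauchy's invariants, $F^T\dot F-\dot F^TF$ is independent of time for the gradient $F$ of an Euler flow. We apply this to $F=L$ and to $F=L(I+G)$. Set $M=L^TL$, and let $B=L^T\dot L-\dot L^TL$, which is constant. Let $\omega_{b,a}$ be the vorticity of $w_{b,a}$. Together with $\det(I+G)=1$, we obtain
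\begin{equation}\label{Cauchy}
\begin{aligned}
M\dot G-\dot G^TM&=h\,\omega_{b,a}-G^TB-BG-\big[G^TBG+G^TM\dot G-\dot G^TMG\big],\\
\tr\dot G&=\big[\tr\big((I-(I+G)^{-1})\dot G\big)\big].
\end{aligned}
\end{equation}
The terms in square brackets are at least quadratic in $(G,\dot G)$.

For any gradient $Z=\nabla\eta$ in $\cW$, where $\eta$ need not be divergence free, we have
\begin{equation}\label{Elliptic}
\|Z\|_\cW\le C\big(\|MZ-Z^TM\|_\cW+\|\tr Z\|_\cW\big).
\end{equation}
Indeed, this holds frequency by frequency. If $M\hat\eta$ is parallel to $\xi$ and $\hat\eta\cdot\xi=0$, then $\hat\eta=0$, because $M$ is positive definite.

Apply \eqref{Elliptic} to $Z=\dot G$. As long as $\|G\|_\cW$ is small, \eqref{Cauchy} gives $\|\dot G\|_\cW\le C(h+\|G\|_\cW)$. For small $h$, Gronwall's inequality and continuity then give $\|G\|_\cW+\|\dot G\|_\cW\le Ch$. Moreover,
\begin{equation}\label{GradW}
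\nabla w(t,\Phi)=L\dot G(I+G)^{-1}L^{-1}.
\end{equation}
So $\nabla w$ stays bounded, and the solution exists on $[0,\tau]$.

Let $G_1$ be the derivative of $G$ with respect to $h$ at $h=0$. It is a gradient, it satisfies $\dot G_1(t,y)=L^{-1}\nabla w_\lin(t,Ly)L$, and $hG_1$ solves \eqref{Cauchy} without the bracketed terms. These terms are $O(h^2)$ in $\cW$. Applying \eqref{Elliptic} and Gronwall's inequality to $G-hG_1$, we get $\|\dot G-h\dot G_1\|_\cW\le Ch^2$. Since $w$ is odd, $\Phi(t,0)=0$. The lemma now follows from \eqref{GradW} and \eqref{LinGrad}.
\end{proof}

\begin{definition}
For $\delta,\tau>0$, let $\cA_\delta(\tau)$ be the uniform closure of the set of paths of odd smooth solutions on $[0,\tau]$ with $u_0\in\cD$ and $\|u_0\|_X<\delta$.
\end{definition}

\begin{proposition}\label{PropReal}
Let $b$ be a null profile, and let $A^s$, $0\le s\le s_0$, solve \eqref{Model} on $[0,\tau]$. If $A^0\in\cA_\delta(\tau)$, then $A^{s_0}\in\cA_\delta(\tau)$.
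\end{proposition}

\begin{proof}
Let $A$ be the path of a solution $u$ as in the definition, and let $0<h\le h_0$. Since $b$ is null, there is a density $a$ with $h\|w_{b,a}\|_X<\delta-\|u_0\|_X$. For every $\lambda$, the datum
\[
u_0+\lambda^{-1}h\,w_{b,a}(\lambda x)
\]
is odd, belongs to $\cD$, and has $X$ norm less than $\delta$. By Lemmas \ref{LemZoom} and \ref{LemRem}, for large $\lambda$ its solution exists on $[0,\tau]$, and its path is within $(C+1)h^2$ of $A+h\cQ_b[A]$.

We start from a solution whose path is within $h$ of $A^0$, and repeat this step $n$ times, with $h=s_0/n$. This is Euler's polygon method for \eqref{Model}, with a local error $O(h^2)$ that is uniform on bounded sets of paths. Since $\cQ_b$ is Lipschitz on bounded sets, the final path converges to $A^{s_0}$ as $n\to\infty$.
\end{proof}

The next lemma transfers the a priori bound to perturbations of these linear flows.

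\begin{lemma}\label{LemTest}
Let $X$ be propagated, $\tau\le T$ and $A\in\cA_{\epsilon/2}(\tau)$. Let $w$ be a smooth solution of \eqref{Pert} on $[0,\tau]$ with $U=Ax$, $w_0\in\cD$ and $\|w_0\|_X\le\epsilon/2$. Then $\|w(\tau)\|_X\le2K$.
\end{lemma}

\begin{proof}
By the first case of Lemma \ref{LemZoom} and (X3), we may assume that $A$ is the path of a solution $u$ with $u_0\in\cD$ and $\|u_0\|_X<\epsilon/2$. By the second case, the solution with datum $u_0+\lambda^{-1}w_0(\lambda x)$ is $u+\lambda^{-1}w^\lambda(t,\lambda x)$, where $w^\lambda\to w$ as $\lambda\to\infty$. Lemma \ref{LemExt} applies to this solution and to $u$. Subtracting and using (X2), we get $\|w^\lambda(\tau)\|_X\le2K$. Now use (X3).
\end{proof}

From now on we fix a \emph{seed}. Take $u_0=\eta\,w_{m_1,a}$, where $a$ is a density and $\eta>0$ is so small that $\|u_0\|_X<\epsilon/2$. The solution is invariant under $H$, so it is odd, and its path is a multiple of $A_0$. Also $\partial_1u_1(0,0)>0$ by \eqref{Tm}. Hence, for all small $\tau$, its path satisfies
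\begin{equation}\label{Seed}
\dot\ell^0A_0\in\cA_{\epsilon/2}(\tau),\qquad \ell^0(0)=0,\qquad \dot\ell^0>0\ \text{ on }[0,\tau].
\end{equation}

\section{Additional Symmetries of a Propagated Norm}\label{SecSym}

In this section we assume that $X$ is propagated and does not control the strain. For $w\in\cD$ with vorticity $\omega$, let $L_\#w$ be the $L^2$ field with vorticity $L^{-T}\omega(L^{-1}x)L^{-1}$.

\begin{proposition}\label{PropAff}
For all $\ell_*>0$ and $w_0\in\cD$, we have
\[
\|L_\#w_0\|_X\le\frac{4K}\epsilon\|w_0\|_X,\qquad L=e^{\ell_*A_0}.
\]
\end{proposition}

\begin{proof}
We may assume that $\|w_0\|_X=\epsilon/2$. By Proposition \ref{PropNull}, the profile $m_1$ is null. By \eqref{Seed} and Propositions \ref{PropAxi} and \ref{PropReal}, for every small $\tau$ there is a path $A=\dot\ell A_0\in\cA_{\epsilon/2}(\tau)$ with $\dot\ell>0$ and $\ell(\tau)=\ell_*$.

The integral $\int_0^\tau|A|\,dt=\ell_*|A_0|$ does not depend on $\tau$. So for small $\tau$, \eqref{Energy} shows that the solution $w$ of \eqref{Pert} with datum $w_0$ exists on $[0,\tau]$ and is bounded in $H^{n+1}$, uniformly in $\tau$. It therefore differs from the solution of the linearized equation by $O(\tau)$ in $H^n$. Since $A$ is symmetric, the linearized equation transports the vorticity as a two-form, and its solution at time $\tau$ is $L_\#w_0$. Lemma \ref{LemTest} gives $\|w(\tau)\|_X\le2K$. Let $\tau\to0$ and use (X3).
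\end{proof}

For the rest of this section, let $d=2$. For $f\in L^2$, let $N(f)=\|u\|_X$, where $u$ is the field with $\nabla u\in L^2$ and vorticity $f$. By Lemma \ref{LemAv}(ii), $N$ is finite and continuous on Schwartz functions. By (X3), it is lower semicontinuous on $L^2$. Proposition \ref{PropAff}, (X2) and the singular value decomposition give
\begin{equation}\label{Affine}
N(f\circ L)\le C_1N(f)\qquad\text{for all }L\in GL_2(\R)\text{ and all }f\in C_c^\infty\text{ with mean zero}.
\end{equation}
We now upgrade this to nonlinear shears. The constant will not depend on the shear.

\begin{proposition}\label{PropShear}
There is a constant $C_2$ such that, for all $g\in C^\infty(\R)$ and all $f\in C_c^\infty$ with mean zero,
\[
N\big(f(x_1,x_2-g(x_1))\big)\le C_2N(f).
\]
\end{proposition}

\begin{proof}
Normalize $f$ so that $C_1N(f)=\epsilon/2$. Choose a $C_c^\infty$ field $v$ that equals $(0,g(x_1))$ on a ball containing the support of $f$ in its interior and centered at the origin. For small $\kappa>0$, consider the initial vorticity
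\[
\omega_0=f(x_1,x_2/\kappa)+\kappa^{1/4}\operatorname{curl}v .
\]
By \eqref{Affine}, $N(\omega_0)\le\epsilon/2+O(\kappa^{1/4})<\epsilon$. So at time $t_\kappa=\kappa^{3/4}$, Lemma \ref{LemExt} gives $N(\omega(t_\kappa))\le K$.

Let $\omega_1$ and $\omega_2$ be the two summands of $\omega_0$, transported by the flow $\Phi$. In the following estimates, $t\le t_\kappa$ and the constants may depend on $f$ and $v$. The velocity generated by $\omega_1$ is bounded by
\[
C\|\omega_1\|_{L^1}^{1/2}\|\omega_1\|_{L^\infty}^{1/2}\le C\kappa^{1/2}.
\]
In the same way, the velocity generated by $\omega_2$ is $O(\kappa^{1/4})$. Hence particles move by $O(\kappa)$, and
\begin{equation}\label{Agent}
\|\omega_2(t)-\omega_2(0)\|_{L^\infty}\le C\kappa^{5/4},
\end{equation}
with supports in a fixed ball. It follows that $u=\kappa^{1/4}v+O(\kappa^{1/2})$, and therefore
\[
\Phi_{t_\kappa}^{-1}(x)=x-\kappa v(x)+O(\kappa^{5/4}).
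\]
Thus $\omega_1(t_\kappa,y_1,\kappa y_2)$ converges uniformly to $f(y_1,y_2-g(y_1))$, with supports in a fixed ball.

The function $\rho_\kappa=\omega(t_\kappa)-\omega_2(0)$ is in $C_c^\infty$, has mean zero, and satisfies $N(\rho_\kappa)\le K+o(1)$. By \eqref{Affine}, $N(\rho_\kappa(y_1,\kappa y_2))\le C_1K+o(1)$. By \eqref{Agent}, the contribution of $\omega_2(t_\kappa)-\omega_2(0)$ to $\rho_\kappa(y_1,\kappa y_2)$ is $O(\kappa^{3/4})$ in $L^2(dy)$. So $\rho_\kappa(y_1,\kappa y_2)\to f(y_1,y_2-g(y_1))$ in $L^2$. Lower semicontinuity gives the result, with $C_2=2C_1^2K/\epsilon$.
\end{proof}

These symmetries determine the norm.

\begin{proposition}\label{PropYud}
We have $C^{-1}\|\omega\|_{L^\infty}\le\|u\|_X\le C\|\omega\|_{L^\infty}$ for all $u\in L^2$.
\end{proposition}

\begin{proof}
Let $\cK$ be the closure in $L^2$ of the set of $f\in C_c^\infty$ with mean zero and $N(f)\le1$. It is convex and symmetric, hence weakly closed. It is invariant under isometries and dilations, and $N\le1$ on $\cK$. It contains every $f\in C_c^\infty$ with $N(f)<1$, since $f-\lambda^{-2}f(\cdot/\lambda)\to f$ in $L^2$ as $\lambda\to\infty$. Each of the following operations maps $\cK$ into $C\cK$, for a fixed constant $C$.
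\begin{enumerate}
\item Composition with an invertible linear map. This is \eqref{Affine}.
\item The shear $f\mapsto f(x_1,x_2-g(x_1))$, for any bounded measurable $g$. This follows from Proposition \ref{PropShear} by approximating $g$ almost everywhere.
\item Multiplication by $\varphi(x_1)$, where $|\varphi|\le1$. If $\varphi=\mathbf 1_E$, take $g=n\mathbf 1_{E^c}$ in the previous operation. As $n\to\infty$, the sheared function converges weakly to $\mathbf 1_E(x_1)f$. The general case follows by convexity.
\end{enumerate}
The same holds with $x_1$ and $x_2$ exchanged. Let $Q=[0,1)^2$.

\emph{Lower bound.} Let $f\in C_c^\infty$ with $N(f)<1$. Applying the third operation in both variables gives $\mathbf 1_Q\,f(x_0+r\,\cdot)\in C\cK$. Letting $r\to0$, we find $|f(x_0)|N(\mathbf 1_Q)\le C$. By (X4), $N(\mathbf 1_Q)>0$. So $\|f\|_{L^\infty}\le CN(f)$ on $C_c^\infty$, and by continuity on Schwartz functions. By \eqref{Tm}, the profile $J\theta$ is then not null. Proposition \ref{PropNull} shows that $X$ controls the vorticity of every $u\in L^2$.

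\emph{Upper bound.} Applying the third operation to a bump function shows that $\mathbf 1_Q\in C\cK$. Let $f$ be supported in $Q$, with $|f|\le1$, and suppose that $f(x)=f_j(x_1)$ on the row $j/n\le x_2<(j+1)/n$, for $0\le j<n$. We lay the rows side by side, by setting $\varphi(x_1)=f_j(x_1-j)$ for $j\le x_1<j+1$, and $\varphi=0$ elsewhere. By the first and third operations,
\[
F(x)=\varphi(x_1)\,\mathbf 1_{[0,n)\times[0,1)}(x)\in C\cK .
\]
Let $g(x_2)=j$ on the $j$-th row, and $g=0$ elsewhere. Then
\[
f(x)=\mathbf 1_{[0,1)}(x_1)\,F(x_1+g(x_2),x_2).
\]
So $f\in C\cK$, with $C$ independent of $n$. Translates and dilates of such functions are dense in $\{f\in L^2:|f|\le1\}$, and hence $N(f)\le C\|f\|_{L^\infty}$ on $L^2$. For a general $u\in L^2$, we mollify and use (X3).
\end{proof}

\section{Main Result}\label{SecMain}

We can now prove that a propagated critical norm satisfies (a) or (b), and that local existence fails otherwise.

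\begin{proof}[Proof of Theorem A]
\emph{Case 1: $X$ controls the strain.} By Lemma \ref{LemExt}, there is $\Lambda$ such that
\begin{equation}\label{StrainBound}
|\sym A(t)|\le\Lambda\qquad\text{for all }\tau\le T,\quad A\in\cA_{\epsilon/2}(\tau),\quad t\le\tau .
\end{equation}
Suppose that some $m_n$ is null. By \eqref{Seed} and Propositions \ref{PropAxi} and \ref{PropReal}, for every small $\tau$ the set $\cA_{\epsilon/2}(\tau)$ contains a path $\dot\ell A_0$ with $\ell(\tau)=\ell_*$. Then $\sup\dot\ell\ge\ell_*/\tau$, which contradicts \eqref{StrainBound} as $\tau\to0$.

Suppose that $J\theta$ is null. Apply Propositions \ref{PropRot} and \ref{PropReal}, starting from the zero solution if $d\ge3$ and from the seed \eqref{Seed} if $d=2$. This again contradicts \eqref{StrainBound}.

So no elementary profile is null. By Proposition \ref{PropNull}, $X$ controls the vorticity and every $\cT_{m_n}$. This is (a).

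\emph{Case 2: $X$ does not control the strain.} If $d=2$, Proposition \ref{PropYud} gives (b). Let $d\ge3$. Take a Schwartz field $w_0$ with spectrum in $\{1\le|\xi|\le2\}$ and $\omega_{23}(0)\ne0$, and let $L=e^{\ell A_0}$. The $(2,3)$ component of the vorticity of $L_\#w_0$ is $e^{2\ell/(d-1)}\omega_{23}(L^{-1}x)$. Its spectrum meets only $O(1+\ell)$ dyadic annuli. By (X4) and Proposition \ref{PropAff},
\[
e^{2\ell/(d-1)}|\omega_{23}(0)|\le C(1+\ell)\|L_\#w_0\|_X\le C(1+\ell)\|w_0\|_X .
\]
This is false for large $\ell$. So Case 2 does not occur for $d\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $E_n$ be the set of $u_0\in X_0$ that have an admissible weak solution on $[0,1/n]$ with $\|u(t)\|_X\le n$ for almost every $t$. By weak continuity and (X3), the bound then holds for every $t$. By Baire's theorem, it suffices to show that each $E_n$ is closed and has empty interior.

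Let $u_0^j\in E_n$ converge to $u_0$ in $X_0$. By (X4) and the energy bound, the corresponding solutions are bounded in $L^\infty_t(L^2\cap C^{1/2})$. By the equation, they are equicontinuous in time with values in $H^{-1}$. A subsequence converges in $C_w([0,1/n];L^2)$ and, for each $t$, locally uniformly in $x$. The limit is an admissible weak solution, and it satisfies $\|u(t)\|_X\le n$ by (X3). So $E_n$ is closed.

Suppose that $E_n$ contains the ball of radius $\epsilon$ about some $\bar u_0\in C_c^\infty$. Choose $T\le1/n$ so that the smooth solution $\bar u$ with this datum exists on $[0,T]$. Let $u$ be a smooth solution on $[0,t]$, where $t\le T$, with $u_0\in C_c^\infty$ and $\|u_0\|_X+\|u_0\|_{L^2}<\epsilon$. As $R\to\infty$, the field $\bar u+u(\cdot-Re_1)$ solves \eqref{Euler} up to an error that tends to zero in every Sobolev norm, uniformly on $[0,t]$. So for large $R$, the smooth solution $u^R$ with datum $\bar u_0+u_0(\cdot-Re_1)$ exists on $[0,t]$, and
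\[
u^R(t,\cdot+Re_1)\to u(t)\quad\text{in }\mathcal S'.
\]
This datum lies in $E_n$. By weak--strong uniqueness \cite{BDS}, every admissible weak solution with this datum equals $u^R$. Hence $\|u^R(t)\|_X\le n$, and (X2) and (X3) give $\|u(t)\|_X\le n$. So $X$ is propagated, which contradicts Theorem A.
\end{proof}

Lemmas \ref{LemExt} and \ref{LemTest}, Proposition \ref{PropAff}, Case 2 for $d\ge3$, and the proof of Theorem B remain valid if solutions at positive times are measured in a second critical norm. Taking this norm to be $\|\nabla u\|_{\dot B^0_{\infty,\infty}}$ proves Remark \ref{RemZyg}.

\begin{proof}[Proof of Corollary \ref{Cor}]
Let $\phi_R=R^{-1}\phi(\cdot/R)$ as before, and let $b$ be any profile. The field $w_{b,\phi_R}$ has $O(R)$ nonzero dyadic blocks, each of size $O(R^{-1})$. So $\|\nabla w_{b,\phi_R}\|_{\dot B^d_{1,q}}\le CR^{1/q-1}$. In case (i), every profile is therefore null. Thus $X$ does not control the vorticity, and both (a) and (b) fail.

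For a unit vector $e$, the integral $\int b\otimes\theta\,\cos(\rho\,\theta\cdot e)\,d\theta$ equals $\int b\otimes\theta\,d\theta+O(\rho^2)$ for $\rho\le1$. By stationary phase, it is $O(\rho^{-1/2})$ for $\rho\ge1$. Hence
\[
\nabla w_{b,\phi_R}(x)=\Big(\int_{-\infty}^{-\log|x|}\phi_R\Big)\int b\otimes\theta\,d\theta+O(R^{-1}).
\]
The matrix $\int m_1\otimes\theta\,d\theta$ is symmetric. So $m_1$ is null in case (ii), and (a) fails there. The same computation shows that $\|\omega\|_{L^\infty}$ does not control the strain, so (b) fails in case (iii). Finally, $\int m_2\otimes\theta\,d\theta=0$, because $m_2$ is orthogonal to the tangential part of every linear field. So $m_2$ is null for the Lipschitz norm, and (a) fails in case (iii) as well. Theorems A and B now apply in all three cases.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BC} J. Bang and A. Cheskidov, \emph{Sharp ill-posedness of the Euler equations in Lorentz spaces}, arXiv:2605.16502.

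\bibitem{BK} F. Bernicot and S. Keraani, \emph{On the global well-posedness of the 2D Euler equations for a large class of Yudovich type data}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem{BL1} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).

\bibitem{BL2} J. Bourgain and D. Li, \emph{Strong illposedness of the incompressible Euler equation in integer $C^m$ spaces}, Geom. Funct. Anal. 25 (2015).

\bibitem{BDS} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi, \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011).

\bibitem{C} D. Chae, \emph{Local existence and blow-up criterion for the Euler equations in the Besov spaces}, Asymptot. Anal. 38 (2004).

\bibitem{Ch} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

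\bibitem{Co} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II}, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CC} A. D. D. Craik and W. O. Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London A 406 (1986).

\bibitem{E} T. M. Elgindi, \emph{Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$}, Ann. of Math. 194 (2021).

\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{Ill-posedness for the incompressible Euler equations in critical Sobolev spaces}, Ann. PDE 3 (2017).

\bibitem{EM} T. M. Elgindi and N. Masmoudi, \emph{$L^\infty$ ill-posedness for a class of equations arising in hydrodynamics}, Arch. Ration. Mech. Anal. 235 (2020).

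\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{KJ} J. Kim and I.-J. Jeong, \emph{A simple ill-posedness proof for incompressible Euler equations in critical Sobolev spaces}, J. Funct. Anal. 283 (2022).

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).

\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and Incompressible Flow}, Cambridge University Press, 2002.

\bibitem{PP} H. C. Pak and Y. J. Park, \emph{Existence of solution for the Euler equations in a critical Besov space $B^1_{\infty,1}(\R^n)$}, Comm. Partial Differential Equations 29 (2004).

\bibitem{SK} K. R. Shikh Khalil, \emph{BMO vorticity strong ill-posedness for the 2d incompressible Euler equation}, arXiv:2611.11950.

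\bibitem{V1} M. Vishik, \emph{Hydrodynamics in Besov spaces}, Arch. Ration. Mech. Anal. 145 (1998).

\bibitem{V2} M. Vishik, \emph{Incompressible flows of an ideal fluid with vorticity in borderline spaces of Besov type}, Ann. Sci. \'Ec. Norm. Sup\'er. 32 (1999).

\bibitem{Y1} V. I. Yudovich, \emph{Non-stationary flow of an ideal incompressible liquid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\bibitem{Y2} V. I. Yudovich, \emph{Uniqueness theorem for the basic nonstationary problem in the dynamics of an ideal incompressible fluid}, Math. Res. Lett. 2 (1995).

\bibitem{ZF} V. Zheligovsky and U. Frisch, \emph{Time-analyticity of Lagrangian particle trajectories in ideal fluid flow}, J. Fluid Mech. 749 (2014).

\end{thebibliography}

\end{document}
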